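\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\re}{\mathrm{re}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\qb}[2]{\begin{bmatrix} #1 \\ #2 \end{bmatrix}_i}

\title[Gram determinants of global bases]
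{Gram determinants of global bases and the Jantzen sum formula for Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Gram determinants of the global bases of all integrable highest weight modules over quantum symmetrizable Kac-Moody algebras. This gives the Jantzen sum formula in every symmetrizable type. In indefinite type, we deduce that every nontrivial Weyl module is reducible in every positive characteristic, and that the Gabber-Kac theorem fails modulo every prime not dividing the symmetrizer.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The {\it global bases}, or {\it canonical bases}, of Kashiwara and Lusztig \cite{Kas91, Lusztig} exist for every symmetrizable Kac-Moody algebra. Their construction was extended to quantum Borcherds algebras in \cite{JKK} and to quantum Borcherds-Bozec algebras by Fan, Kang, Kim and Tong \cite{FKKT}. In each setting, the integrable highest weight module $V(\lambda)$ has an integral form spanned by the global basis, and a bilinear form for which this basis is orthonormal at $q=0$.

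The integral form can be specialized to a root of unity or to a field of positive characteristic. The result is a {\it Weyl module}, and its simple quotient is obtained by dividing out the radical of the bilinear form. The first problem of the modular theory is therefore to compute the Gram determinant of the global basis.

In finite type, the answer is the {\it sum formula} of Jantzen and Andersen \cite{Jan, And}; see \cite{APW, AK} for quantum groups. In affine type, the determinant was found for the basic representations of simply-laced and twisted types \cite{DKK, BK, Tsu}, and Lai exhibited many reducible Weyl modules of higher level \cite{Lai}. For an arbitrary symmetrizable type, Kac and Kazhdan computed the determinant of a Verma module up to a factor independent of the highest weight \cite{KK79}, and Joseph and Letzter did the same for quantum groups \cite{Jo, JL}. This factor is irrelevant for generic $q$, but it has zeros and poles at roots of unity. To our knowledge, in indefinite type no formula was known either for this factor or for the determinant of $V(\lambda)$.

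We solve both problems for all symmetrizable Kac-Moody algebras. In the terminology of \cite{FKKT}, this is the case in which all indices are real; imaginary indices are not treated here. Write products additively, and let $\{m\}$ stand for $q^m-q^{-m}$. Let $J(\lambda)$ be the generating series of the Gram determinants of the weight spaces of $V(\lambda)$, and let $\chi$ denote the Weyl-Kac character. Put
$$S(\lambda)=\sum_{\alpha,\,n}\mult(\alpha)\,\Big\{(\lambda+\rho,\alpha)-\frac n2(\alpha,\alpha)\Big\}\,\chi(\lambda-n\alpha),$$
where the sum is over the positive roots $\alpha$ and the integers $n\ge1$ for which the number in braces is positive. Our main result (Theorem \ref{main}) is the identity
$$J(\lambda)=S(\lambda)-S(0)\,\chi(\lambda).$$
In finite type $S(0)=0$, and we recover Jantzen's formula. In general, $S(0)$ supplies the factor missing from the Kac-Kazhdan formula.

The identity yields the sum formula for all Weyl modules (Corollary \ref{sum}) and the discriminants of the integral root spaces (Corollary \ref{disc}). In finite type, a given Weyl module is simple in every large characteristic, and the same is true of the basic representation of a simply-laced affine algebra. We show that the opposite holds in indefinite type. Every nontrivial Weyl module is reducible in {\it every} positive characteristic (Theorem \ref{reducible}). Moreover, the presentation theorem of Gabber and Kac \cite{GK} fails modulo every prime that does not divide the symmetrizer, however large the prime is (Theorem \ref{GKfails}).

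As in the work of Andersen and Kulkarni \cite{AK}, we regard the coefficients of the sum formula as Euler characteristics of torsion. The proofs in finite type use the longest element of the Weyl group and Kempf's vanishing theorem. We work instead with the Bernstein-Gelfand-Gelfand (BGG) resolution for generic $q$. This resolution is not exact over the integral form, and the main point is to show that its torsion does not contribute at dominant weights (Corollary \ref{vanish}).

To prove this, we identify a complex built from the $f_i$ with a complex built from the $e_i$. We then compute the torsion of the second complex by filtering $V(\lambda)$ with Demazure modules. Complexes of weight spaces of this kind go back to Zelevinsky \cite{Zel}, and our identification resembles the dynamical Weyl group \cite{EV}. The use of Demazure crystals for vanishing theorems is due to Ryom-Hansen \cite{RH}.

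Section 1 collects the facts we need about global bases and Verma modules. Section 2 expresses the Gram determinant through the torsion of the BGG resolution, and Section 3 controls that torsion. The determinant formula is proved in Section 4. Section 5 contains the applications to indefinite type.

\section{Global bases and the contravariant form}

Let $A=(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix with $I$ finite, and let $\g$ be its Kac-Moody algebra. We use the notation $P$, $P^+$, $P^\vee$, $Q$, $Q_+$, $\alpha_i$, $h_i$, $W$ of \cite[Section 1]{FKKT}. In particular, $(\alpha_i,\nu)=r_i\langle h_i,\nu\rangle$ with $r_i\in\Z_{>0}$, and $|\beta|$ is the height of $\beta\in Q_+$. We write $s_i$ for the simple reflections, $l(w)$ for the length of $w$, and $(-1)^w=(-1)^{l(w)}$. Let $\Delta_+=\Delta_+^{\re}\sqcup\Delta_+^{\im}$ be the set of positive roots.

Choose $\rho\in P$ with $\langle h_i,\rho\rangle=1$ for all $i$. For $\nu\in P$ and $\beta\in Q$, put
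$$w\cdot\nu=w(\nu+\rho)-\rho,\qquad r_\beta=\tfrac12(\beta,\beta),\qquad c(\nu,\nu-\beta)=(\nu+\rho,\beta)-r_\beta\in\Z.$$
Since $2c(\nu,\mu)=(\nu+\rho,\nu+\rho)-(\mu+\rho,\mu+\rho)$, the number $c(\nu,\mu)$ is invariant under the dot action on either argument. It is positive if $\mu<\nu$ and both weights are dominant.

We use formal series $X=\sum_\nu [X]_\nu\, e^\nu$ supported in finitely many cones $\nu_0-Q_+$. Set
$$R=\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})^{\mult(\alpha)}=\sum_{w\in W}(-1)^we^{w\cdot0},\qquad R^{-1}=\sum_\beta\mathcal P(\beta)e^{-\beta}.$$
We put $\chi(\nu)=R^{-1}\sum_w(-1)^we^{w\cdot\nu}$ whenever this is such a series. It is either zero or, up to sign, the character of an integrable highest weight module. In particular, it is $W$-invariant.

Let $\A=\Z[q,q^{-1}]$. We write the group $\Gamma=\Q(q)^\times/\A^\times$ additively and denote the projection by $\dv:\Q(q)^\times\to\Gamma$. For a nonzero integer $m$, let
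$$\{m\}=\dv(q^m-q^{-m}).$$

Let $U=U_q(\g)$ be generated by $e_i$, $f_i$, $q^h$, where $[e_i,f_i]=(K_i-K_i^{-1})/(q_i-q_i^{-1})$, $q_i=q^{r_i}$ and $K_i=q^{r_ih_i}$. Let $U^-_\A$ be the $\A$-subalgebra generated by the divided powers $f_i^{(n)}$. We denote by $\sigma$ the anti-involution of $U$ which exchanges $e_i$ with $f_i$ and fixes $q^h$. We denote by $*$ the anti-involution of $U^-$ fixing all $f_i$.

The graded dual $N^\vee$ of a weight module $N$ is a $U$-module through $\sigma$. A highest weight module $N$ with generator $v$ carries the {\it contravariant form}, determined by $(v,v)=1$ and $(xu,u')=(u,\sigma(x)u')$. Equivalently, there is a homomorphism $N\to N^\vee$.

For $\lambda\in P^+$, the global basis $\{G(b)\mid b\in\mathcal B(\lambda)\}$ is an $\A$-basis of $V(\lambda)^\A=U^-_\A v_\lambda$. On each weight space, the contravariant form is a scalar multiple of the polarization used in \cite{Kas91, FKKT}.

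\begin{definition}
The {\it Gram series} of $V(\lambda)$ is
$$J(\lambda)=\sum_\mu \dv\det\big((G(b),G(b'))\big)_{b,b'\in\mathcal B(\lambda)_\mu}\ e^\mu .$$
\end{definition}

\begin{proposition}[{\cite{Kas91, Kas93}}]\label{strings}
Let $\lambda\in P^+$ and $i\in I$.
\begin{itemize}
\item[(a)] Let $V^{(h)}=\sum_{n\ge0,\,|\beta|\le h}f_i^nV(\lambda)_{\lambda-\beta}$. This space is spanned by the $G(b)$ such that the top of the $i$-string through $b$ has weight $\lambda-\beta$ with $|\beta|\le h$. It is stable under $f_i$ and $U^+$.

On $V^{(h)}/V^{(h-1)}$, the $e_j$ with $j\neq i$ act by zero. If $v_0,\dots,v_m$ are the global basis vectors of one $i$-string in this quotient, then
\begin{equation}\label{sl2}
f_i^{(a)}v_n=\qb{n+a}{a}v_{n+a},\qquad e_i^{(a)}v_n=\qb{m-n+a}{a}v_{n-a}.
\end{equation}

\item[(b)] The Demazure module $V_w=U^+V(\lambda)_{w\lambda}$ is spanned by the $G(b)$ with $b$ in a subset $\mathcal B_w\subset\mathcal B(\lambda)$. Every finite subset of $\mathcal B(\lambda)$ lies in some $\mathcal B_w$. If $s_iw>w$, then $\mathcal B_{s_iw}$ contains $\mathcal B_w$ and is a union of $i$-strings. Each of these strings either lies in $\mathcal B_w$ or meets $\mathcal B_w$ exactly in its top element.
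\end{itemize}
\end{proposition}

We will often use the identity
\begin{equation}\label{binom}
\dv\qb{n+a}{a}=\sum_{k=1}^n\big(\{r_i(k+a)\}-\{r_ik\}\big).
\end{equation}

\begin{lemma}\label{Jinv}
The series $J(\lambda)$ is $W$-invariant.
\end{lemma}

\begin{proof}
Let $a=\langle h_i,\mu\rangle\ge0$. The isomorphisms $f_i^{(a)}:V(\lambda)_\mu\to V(\lambda)_{s_i\mu}$ and $e_i^{(a)}:V(\lambda)_{s_i\mu}\to V(\lambda)_\mu$ are adjoint. By \eqref{sl2}, they have the same determinant. Hence the Gram determinants at $\mu$ and $s_i\mu$ agree.
\end{proof}

We equip the Verma module $M(\nu)$ with an $\A$-basis of $U^-_\A v_\nu$. The entries of its Gram matrices are Laurent polynomials in the eigenvalues $z_i$ of $K_i$ on $v_\nu$. For $\alpha=\sum k_i\alpha_i$, write $z^\alpha=\prod z_i^{k_i}$. The quantum Kac-Kazhdan formula reads as follows.

\begin{proposition}[{\cite[4.1.16]{Jo}, \cite{JL}}]\label{KK}
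There is an element $D_\beta\in\Q(q)^\times$ such that the Gram determinant of $M(\nu)_{\nu-\beta}$ is
$$D_\beta\prod_{\alpha\in\Delta_+}\prod_{n\ge1}\big(z^\alpha q^{(\rho,\alpha)-nr_\alpha}-z^{-\alpha}q^{-(\rho,\alpha)+nr_\alpha}\big)^{\mult(\alpha)\mathcal P(\beta-n\alpha)}.$$
\end{proposition}

Let $(\ ,\ )_L$ be Lusztig's non-degenerate form on $U^-$, normalized by $(f_i,f_i)_L=(1-q_i^2)^{-1}$. By the commutation formula \cite[3.1.6]{Lusztig}, the coefficient of $z^{-\beta}$ in the Gram matrix of $M(\nu)_{\nu-\beta}$ is the matrix of $(\ ,\ )_L$ multiplied by a unit of $\A$. Thus $D_\beta$ is, up to a unit, the determinant of $(\ ,\ )_L$ on $(U^-_\A)_{-\beta}$. Put
$$D=\sum_\beta \dv(D_\beta)\,e^{-\beta},\qquad d=RD,\qquad d^{\re}=-\sum_{\alpha\in\Delta_+^{\re}}\sum_{n\ge1}\{nr_\alpha\}\,e^{-n\alpha}.$$

\begin{lemma}\label{dinv}
The series $d-d^{\re}$ is $W$-invariant.
\end{lemma}

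\begin{proof}
Fix $i$, and let $U^-[i]$ be the orthogonal complement of $U^-f_i$. Project the global basis elements $G(b)\notin U^-f_i$ orthogonally to $U^-[i]$, and let $D_i$ be the Gram series of the resulting basis.

Lusztig's symmetry $T_i$ identifies $U^-[i]$ with $U^-[i]^*$ and acts on weights by $s_i$. It preserves the form \cite[38.2.1]{Lusztig} and the projected bases \cite[Theorem 1.2]{Lus96}. The map $*$ preserves the form and the global basis. Hence $D_i$ is $s_i$-invariant.

The elements $G(b)f_i^{(n)}$ with $G(b)\notin U^-f_i$ form an $\A$-basis of $U^-_\A$. Replacing each $G(b)$ by its projection is a unitriangular change of basis. For $x,x'\in U^-[i]$, we have
$$(xf_i^{(n)},x'f_i^{(m)})_L=\delta_{nm}\,(x,x')_L\prod_{k=1}^n(1-q_i^{2k})^{-1}.$$
The character of $U^-[i]$ is $(1-e^{-\alpha_i})R^{-1}$. Therefore
$$d=\frac{R}{1-e^{-\alpha_i}}\,D_i-\sum_{k\ge1}\{kr_i\}\,e^{-k\alpha_i}.$$
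The assertion follows because $s_i$ permutes $\Delta_+\setminus\{\alpha_i\}$.
\end{proof}

\section{Torsion of BGG complexes}

Let $C$ be a finite exact complex of finite-dimensional $\Q(q)$-vector spaces, each with a basis given up to a change of basis over $\A$. For each $n$, choose a family $\mathbf s_n$ in $C_n$ which is mapped bijectively to a basis of $\partial C_n$. The {\it torsion} of $C$ is
$$t(C)=\sum_n(-1)^n\dv\det(\partial\mathbf s_{n+1},\mathbf s_n)\in\Gamma .$$
For example, $t(C_1\xrightarrow{\partial}C_0)=\dv\det\partial$. We use the following standard properties \cite[Appendix A]{GKZ}.
\begin{itemize}
\item[(T1)] Torsion is additive in short exact sequences compatible with the bases.
\item[(T2)] If $\varphi:C\to C'$ is an isomorphism, then $t(C')-t(C)=\sum_n(-1)^n\dv\det\varphi_n$.
\item[(T3)] For a finite double complex with exact rows and columns, the alternating sum of the torsions of the rows equals that of the columns.
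\item[(T4)] The dual complex, with $C_n^*$ in degree $-n$ and with the dual bases, has torsion $-t(C)$.
\end{itemize}

For $\nu\in P^+$ and a reduced expression $w=s_{i_l}\cdots s_{i_1}$, set
$$\theta^\nu_w=f_{i_l}^{(a_l)}\cdots f_{i_1}^{(a_1)},\qquad a_k=\langle h_{i_k},s_{i_{k-1}}\cdots s_{i_1}(\nu+\rho)\rangle.$$
This element does not depend on the reduced expression \cite[39.3.7]{Lusztig}, and $\theta_w^\nu v_\nu$ generates the submodule $M(w\cdot\nu)\subset M(\nu)$. If $w$ covers $w'$ in the Bruhat order, then $\theta^\nu_w=\theta^\nu_{w,w'}\theta^\nu_{w'}$ for a unique $\theta^\nu_{w,w'}\in U^-$.

\begin{proposition}[{\cite{HK}}]\label{BGG}
There are signs $\epsilon(w,w')$, with product $-1$ on every Bruhat interval of length two, such that the maps $v_{w\cdot\nu}\mapsto\sum_{w'}\epsilon(w,w')\theta^\nu_{w,w'}v_{w'\cdot\nu}$ define an exact complex
$$\cdots\to\bigoplus_{l(w)=2}M(w\cdot\nu)\to\bigoplus_{l(w)=1}M(w\cdot\nu)\to M(\nu)\to V(\nu)\to0 .$$
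\end{proposition}

We denote this complex by $\mathrm{BGG}(\nu)$, placing $V(\nu)$ in degree $0$, and set
$$\tau(\nu)=\sum_\eta t\big(\mathrm{BGG}(\nu)_\eta\big)\,e^\eta .$$

\begin{definition}
Let $N$ be a module in the category $\mathcal O$ and let $\mu\in P$. The complex $F_\mu(N)$ has the term $\bigoplus_{l(w)=n}N_{\mu-w\cdot0}$ in degree $n$. The components of its differential are the operators $\epsilon(w,w')(\theta^0_{w,w'})^*$.
\end{definition}

This is a finite complex. The functor $F_\mu$ is exact and involves only the weights $\ge\mu$. If $\nu\neq\mu$, then $*$ identifies $F_\mu(M(\nu))$ with $\mathrm{BGG}(0)_{\mu-\nu}$, shifted by one degree. Hence $F_\mu(M(\nu))$ is exact, and
\begin{equation}\label{Fverma}
t\big(F_\mu(M(\nu))\big)=-[\tau(0)]_{\mu-\nu}.
\end{equation}

\begin{lemma}\label{verma}
Assume that $\nu-\mu\in Q$ and $c(\nu,\mu)\neq0$.
\begin{itemize}
\item[(a)] The complex $F_\mu(N)$ is exact for every subquotient $N$ of $M(\nu)$ or $M(\nu)^\vee$.
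\item[(b)] We have
$$t\big(F_\mu(M(\nu)^\vee)\big)-t\big(F_\mu(M(\nu))\big)=[d]_{\mu-\nu}+\sum_{\substack{\alpha\in\Delta_+,\ n\ge1\\ \nu-n\alpha=\mu}}\mult(\alpha)\,\{c(\nu,\mu)/n\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) By the quantum Casimir operator \cite[6.1.7]{Lusztig}, each simple subquotient $L(\nu')$ of $M(\nu)$ or $M(\nu)^\vee$ satisfies $c(\nu',\mu)=c(\nu,\mu)$. Only the finitely many subquotients with $\nu'\ge\mu$ contribute to $F_\mu$. It therefore suffices to treat $L(\nu)$ with $\nu\ge\mu$. We use induction on $|\nu-\mu|$. The complex is exact for $M(\nu)$, and by induction it is exact for the kernel of $M(\nu)\to L(\nu)$. Hence it is exact for $L(\nu)$.

(b) Deform $M(\nu)$ to a module $M_z$ by letting $K_i$ act on the generator by $zq^{(\alpha_i,\nu)}$, keeping the grading. The complexes $F_\mu(M_z)$ and $F_\mu(M_z^\vee)$ are defined over $\Q(q)[z^{\pm1}]$ and are exact at $z=1$. Thus their torsions over $\Q(q,z)$ are regular and nonzero at $z=1$, and specialize to the torsions in the statement.

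Over $\Q(q,z)$, the contravariant form is an isomorphism $M_z\to M_z^\vee$. We apply (T2) and Proposition \ref{KK}. The factors $D_\beta$ contribute $[d]_{\mu-\nu}$. The factor indexed by $(\alpha,n)$ occurs with the exponent
$$\mult(\alpha)\sum_w(-1)^w\mathcal P(\nu-\mu+w\cdot0-n\alpha)=\mult(\alpha)\,\delta_{\nu-n\alpha,\,\mu}.$$
If $\nu-n\alpha=\mu$, then $(\nu+\rho,\alpha)-nr_\alpha=c(\nu,\mu)/n\neq0$. So we may put $z=1$.
\end{proof}

For $\lambda,\mu\in P^+$ with $\mu<\lambda$, define
\begin{equation}\label{Sigma}
\Sigma(\lambda,\mu)=\sum_{\substack{w\in W,\ \alpha\in\Delta_+,\ n\ge1\\ w\cdot\lambda-n\alpha=\mu}}(-1)^w\mult(\alpha)\,\{c(\lambda,\mu)/n\}.
\end{equation}

\begin{proposition}\label{reduction}
Let $\lambda,\mu\in P^+$ with $\mu<\lambda$. Then
\begin{align}
t\big(F_\mu(V(\lambda))\big)&=[R\tau(\lambda)]_\mu-[R\tau(0)\chi(\lambda)]_\mu,\label{red1}\\
[RJ(\lambda)]_\mu&=[Rd\,\chi(\lambda)]_\mu+\Sigma(\lambda,\mu)-2[R\tau(\lambda)]_\mu.\label{red2}
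\end{align}
\end{proposition}

\begin{proof}
We have $c(w\cdot\lambda,\mu)=c(\lambda,\mu)>0$. By Lemma \ref{verma}(a), applying $F_\mu$ to $\mathrm{BGG}(\lambda)$ and to its dual gives two finite double complexes with exact rows and columns. By (T3) and (T4),
\begin{align*}
t\big(F_\mu(V(\lambda))\big)-\sum_w(-1)^w\,t\big(F_\mu(M(w\cdot\lambda))\big)&=[R\tau(\lambda)]_\mu,\\
t\big(F_\mu(V(\lambda)^\vee)\big)-\sum_w(-1)^w\,t\big(F_\mu(M(w\cdot\lambda)^\vee)\big)&=-[R\tau(\lambda)]_\mu.
\end{align*}
The first equation and \eqref{Fverma} give \eqref{red1}. Applying (T2) to the isomorphism $V(\lambda)\to V(\lambda)^\vee$, we get
$$t\big(F_\mu(V(\lambda)^\vee)\big)-t\big(F_\mu(V(\lambda))\big)=[RJ(\lambda)]_\mu.$$
Subtracting the first equation from the second and using Lemma \ref{verma}(b), we obtain \eqref{red2}.
\end{proof}

\section{Demazure modules and vanishing of torsion}

In this section we show that the last term of \eqref{red2} is zero. Fix $\lambda,\mu\in P^+$ with $\mu<\lambda$, and write $V=V(\lambda)$. All determinants are taken in the global basis. For $x,y\in W$, set
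$$V(x,y)=V_{x(\mu+\rho)-y\rho},\qquad \mathtt E_x=\sigma(\theta^\mu_x)\in U^+,\qquad \mathtt F_y=(\theta_y^0)^*\in U^-.$$
Thus $V(x,1)=V_{x\cdot\mu}$ and $V(1,y)=V_{\mu-y\cdot0}$.

If $s_ix>x$ and $a=\langle h_i,x(\mu+\rho)\rangle$, then $\mathtt E_{s_ix}=\mathtt E_xe_i^{(a)}$, and $e_i^{(a)}$ maps $V(s_ix,y)$ to $V(x,y)$. If $s_iy>y$ and $b=\langle h_i,y\rho\rangle$, then $\mathtt F_{s_iy}=\mathtt F_yf_i^{(b)}$, and $f_i^{(b)}$ maps $V(x,s_iy)$ to $V(x,y)$.

\begin{lemma}\label{rankone}\
\begin{itemize}
\item[(a)] The operators $\mathtt E_x\mathtt F_y$ and $\mathtt F_y\mathtt E_x$ define the same map $\pi_{x,y}:V(x,y)\to V_\mu$.
\item[(b)] Assume that $s_ix>x$ and $s_iy>y$, and let $a,b$ be as above. Then the maps
$$e_i^{(a)}:V(s_ix,y)\to V(x,y),\qquad f_i^{(b)}:V(x,s_iy)\to V(x,y)$$
are injective and have the same image. The resulting isomorphism $\varphi:V(s_ix,y)\to V(x,s_iy)$ satisfies $\pi_{x,s_iy}\,\varphi=\pi_{s_ix,y}$. If $\eta=x(\mu+\rho)-s_iy\rho$, then
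\begin{equation}\label{detphi}
\dv\det\varphi=\sum_{k\ge1}\big(\{r_i(k+a)\}-\{r_i(k+b)\}\big)\dim V_{\eta+k\alpha_i}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices to show that the two composites $V(s_ix,s_jy)\to V(x,y)$ agree whenever $s_ix>x$ and $s_jy>y$. This is clear if $i\ne j$. If $i=j$, then $h_i$ takes the value $b-a$ on $V(s_ix,s_iy)$. On a vector of $h_i$-weight $m$, we have
$$e_i^{(a)}f_i^{(b)}=\sum_{k\ge0}\qb{a-b+m}{k}f_i^{(b-k)}e_i^{(a-k)}.$$
For $m=b-a$, only the term $k=0$ survives.

(b) The $h_i$-weights of $V(s_ix,y)$, $V(x,s_iy)$ and $V(x,y)$ are $-a-b$, $a+b$ and $a-b$, respectively, and $a,b>0$. Hence both maps are injective. The image of each is the part of $V(x,y)$ lying in the $U_{q_i}(\mathfrak{sl}_2)$-isotypic components of highest weight at least $a+b$. The relation with $\pi$ follows from (a).

To compute the determinant, we use the filtration of Proposition \ref{strings}(a). On a string with top weight $\eta+n\alpha_i$, formula \eqref{sl2} shows that $\varphi$ is multiplication by $\qb{n+a}{a}\big/\qb{n+b}{b}$. The number of such strings with $n\ge k$ is $\dim V_{\eta+k\alpha_i}$. Now apply \eqref{binom}.
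\end{proof}

\begin{definition}
Let $X$ be a graded subquotient of the $U^+$-module $V$. The complex $E_\mu(X)$ has the term $\bigoplus_{l(x)=n}X_{x\cdot\mu}$ in degree $n$. The components of its differential are the operators $\epsilon(x^{-1},x'^{-1})\,\sigma(\theta^\mu_{x,x'})$.
\end{definition}

This is a complex because inversion preserves the Bruhat order. Put
$$N(x)=\{\gamma\in\Delta_+\mid x^{-1}\gamma<0\},\qquad g_k(\gamma,\xi)=\{kr_\gamma-(\gamma,\xi)\}-\{kr_\gamma\},$$
where $\gamma$ is real and $(\gamma,\xi)<0$ in the second formula. Define
\begin{align*}
\kappa_x(X)&=\sum_{\gamma\in N(x)}\sum_{k\ge1}g_k\big(\gamma,x(\mu+\rho)\big)\dim X_{x\cdot\mu-k\gamma},\\
\kappa'_y&=\sum_{\gamma\in N(y)}\sum_{k\ge1}g_k(\gamma,y\rho)\dim V_{\mu-y\cdot0+k\gamma}.
\end{align*}

\begin{proposition}\label{EF}
The complexes $E_\mu(V)$ and $F_\mu(V)$ are isomorphic. Only finitely many triples $(x,\gamma,k)$ with $\gamma\in N(x)$ satisfy $V_{x\cdot\mu-k\gamma}\ne0$, and
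$$t\big(F_\mu(V)\big)+\sum_y(-1)^y\kappa'_y=t\big(E_\mu(V)\big)+\sum_x(-1)^x\kappa_x(V).$$
\end{proposition}

\begin{proof}
Choose a reduced expression of $x$, and move its letters one at a time from the first argument to the second by Lemma \ref{rankone}(b). This gives an isomorphism
$$\varphi_x:V(x,1)\to V(1,x^{-1})\qquad\text{with}\qquad \mathtt F_{x^{-1}}\varphi_x=\mathtt E_x .$$
By the same lemma, $\mathtt F_y$ is injective on $V(1,y)$. If $x$ covers $x'$, then the maps $(\theta^0_{x^{-1},x'^{-1}})^*\varphi_x$ and $\varphi_{x'}\sigma(\theta^\mu_{x,x'})$ both become $\mathtt E_x$ after composition with $\mathtt F_{x'^{-1}}$. Hence they are equal, and the $\varphi_x$ form an isomorphism of complexes.

A typical step in $\varphi_x$ goes from $V(s_iu,y)$ to $V(u,s_iy)$, where $x=y^{-1}s_iu$ and the lengths add. Let $a,b,\eta$ be the data of Lemma \ref{rankone}(b) for this step. Put $\gamma=y^{-1}\alpha_i$ and $\gamma'=u^{-1}\alpha_i$. As the step varies, $\gamma$ runs through $N(x)$ and $\gamma'$ runs through $N(x^{-1})$. We have
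\begin{align*}
-(\gamma,x(\mu+\rho))&=r_ia, & x\cdot\mu-k\gamma&=y^{-1}s_i(\eta+k\alpha_i),\\
-(\gamma',x^{-1}\rho)&=r_ib, & \mu-x^{-1}\cdot0+k\gamma'&=u^{-1}(\eta+k\alpha_i).
\end{align*}
The weight multiplicities of $V$ are $W$-invariant. Since $\mu-x^{-1}\cdot0+k\gamma'\le\lambda$ for only finitely many triples, the finiteness assertion follows. Summing \eqref{detphi} over the steps, we get
$$\dv\det\varphi_x=\kappa_x(V)-\kappa'_{x^{-1}}.$$
It remains to apply (T2).
\end{proof}

\begin{proposition}\label{demazure}
We have $t\big(E_\mu(V)\big)+\sum_x(-1)^x\kappa_x(V)=0$.
\end{proposition}

\begin{proof}
Only finitely many weight spaces of $V$ are involved, so we may replace $V$ by a large Demazure module $V_w$. Filter $V_w$ by the Demazure modules along a reduced expression of $w$. Refine each step $V_{w'}\subset V_{s_iw'}$ by the filtration of Proposition \ref{strings}(a). All terms are $U^+$-modules spanned by global basis vectors. By Proposition \ref{strings}(b), the layers are direct sums of modules $X$ of two kinds:
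\begin{itemize}
\item[(i)] $X=\Q(q)v_\lambda$;
\item[(ii)] $X$ is an $i$-string modulo its top. It has a basis $v_1,\dots,v_m$, on which $e_i$ acts by \eqref{sl2} with $v_0=0$, and the other $e_j$ act by zero.
\end{itemize}
By (T1), it suffices to show in each case that $E_\mu(X)$ is exact and that
\begin{equation}\label{layer}
t\big(E_\mu(X)\big)+\sum_x(-1)^x\kappa_x(X)=0.
\end{equation}

In case (i), we have $E_\mu(X)=0$ because $\lambda\notin W\cdot\mu$. If $\gamma\in N(x)$, then
$$(\gamma,x(\mu+\rho)-k\gamma)<0<(\gamma,\lambda+\rho).$$
Hence $x\cdot\mu-k\gamma\ne\lambda$, and all $\kappa_x(X)$ vanish.

In case (ii), the $h_i$-weights of $X$ are $m-2,m-4,\dots,-m$. Thus the set of weights of $X$ is stable under the dot action of $s_i$. It follows that the terms with $\gamma\neq\alpha_i$ in $\sum_x(-1)^x\kappa_x(X)$ cancel in pairs under $(x,\gamma,k)\mapsto(s_ix,s_i\gamma,k)$.

The weight of $\sigma(\theta^\mu_{x,x'})$ is a positive multiple of the root whose reflection takes $x'$ to $x$. So this operator acts on $X$ by zero unless $x=s_ix'$. Therefore $E_\mu(X)$ is the direct sum of the complexes
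\begin{equation}\label{twoterm}
e_i^{(a)}:X_{x\cdot\mu}\longrightarrow X_{s_ix\cdot\mu}\qquad\big(s_ix<x,\ \ a=-\langle h_i,x(\mu+\rho)\rangle\big),
\end{equation}
placed in degrees $l(x)$ and $l(x)-1$. The condition $s_ix<x$ means exactly that $\alpha_i\in N(x)$.

Suppose first that $X_{x\cdot\mu}=0$. Then \eqref{twoterm} is zero. Since $\langle h_i,x\cdot\mu\rangle\le-2$, we also have $X_{x\cdot\mu-k\alpha_i}=0$ for all $k\ge1$.

Suppose next that $X_{x\cdot\mu}$ is spanned by $v_n$. Then \eqref{twoterm} is an isomorphism with determinant $\qb{m-n+a}{a}$, and $X_{x\cdot\mu-k\alpha_i}\neq0$ exactly for $k\le m-n$. By \eqref{binom}, the image of this determinant in $\Gamma$ is the part of $\kappa_x(X)$ with $\gamma=\alpha_i$. It enters the torsion with the sign $-(-1)^x$. This proves \eqref{layer}.
\end{proof}

\begin{corollary}\label{vanish}
If $\lambda,\mu\in P^+$ and $\mu<\lambda$, then $[R\tau(\lambda)]_\mu=0$.
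\end{corollary}

\begin{proof}
Propositions \ref{EF} and \ref{demazure} give $t(F_\mu(V(\lambda)))=-\sum_y(-1)^y\kappa_y'$. Combining this with \eqref{red1}, we obtain
\begin{equation}\label{universal}
[R\tau(\lambda)]_\mu=[Z\chi(\lambda)]_\mu,
\end{equation}
where
$$Z=R\tau(0)-\sum_y(-1)^y\sum_{\gamma\in N(y)}\sum_{k\ge1}g_k(\gamma,y\rho)\,e^{y\cdot0-k\gamma}.$$
The series $Z$ has no constant term and depends on neither $\lambda$ nor $\mu$.

Given $0\neq\beta\in Q_+$, choose $\lambda$ such that $\lambda-\beta\in P^+$ and $\langle h_i,\lambda\rangle\ge|\beta|$ for all $i$. In the weights $\ge\lambda-\beta$, the complex $\mathrm{BGG}(\lambda)$ reduces to the map $M(\lambda)\to V(\lambda)$, which is an isomorphism of $\A$-forms there. In these weights, therefore, $\tau(\lambda)=0$ and $\chi(\lambda)=e^\lambda R^{-1}$. Now \eqref{universal} gives $[ZR^{-1}]_{-\beta}=0$. As $\beta$ is arbitrary, we conclude that $Z=0$.
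\end{proof}

\section{The determinant formula}

\begin{definition}
For $\lambda\in P^+$, set
$$S(\lambda)=\sum_{\alpha\in\Delta_+}\ \sum_{\substack{n\ge1\\ nr_\alpha<(\lambda+\rho,\alpha)}}\mult(\alpha)\,\{(\lambda+\rho,\alpha)-nr_\alpha\}\ \chi(\lambda-n\alpha).$$
\end{definition}

The terms of $RS(\lambda)$ are indexed by triples $(w,\alpha,n)$. The term of such a triple is
\begin{equation}\label{term}
(-1)^w\mult(\alpha)\,\{c(\lambda,\mu)/n\}\,e^\mu,\qquad \mu=w\cdot(\lambda-n\alpha).
\end{equation}
If $\alpha$ is real, put $a=(\lambda+\rho,\alpha)/r_\alpha$, so that $0<n<a$. Define
\begin{equation}\label{triple}
(w',\gamma,n')=\begin{cases}(w,\ w\alpha,\ n)&\text{if}\ w\alpha>0,\\ (ws_\alpha,\ -w\alpha,\ a-n)&\text{if}\ w\alpha<0.\end{cases}
\end{equation}
The second case occurs only for real $\alpha$. In both cases $\mu=w'\cdot\lambda-n'\gamma$, with $\gamma\in\Delta_+$ and $n'\ge1$. Hence each $\mu$ receives finitely many terms. So $S(\lambda)$ is a well-defined $W$-invariant series supported in the weights $<\lambda$.

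\begin{lemma}\label{Scoef}
If $\lambda,\mu\in P^+$ and $\mu<\lambda$, then
$$[RS(\lambda)]_\mu=\Sigma(\lambda,\mu)+[Rd^{\re}\chi(\lambda)]_\mu .$$
\end{lemma}

\begin{proof}
Suppose that $\mu=w'\cdot\lambda-n'\gamma$ with $\gamma\in\Delta_+$ and $n'\geq 1$. Then
$$(\lambda+\rho,w'^{-1}\gamma)-n'r_\gamma=c(\lambda,\mu)/n'>0.$$
The root $\alpha=w'^{-1}\gamma$ is positive: for real $\gamma$ this follows from the inequality, and for imaginary $\gamma$ it is automatic. Thus $(w',\gamma,n')$ arises exactly once from the first case of \eqref{triple}. These terms add up to $\Sigma(\lambda,\mu)$.

If $\gamma$ is real, the inequality says that $n'<a$. So $(w',\gamma,n')$ also arises exactly once from the second case. There $(\lambda+\rho,\alpha)-nr_\alpha=n'r_\gamma$, and the coefficient is $-(-1)^{w'}\{n'r_\gamma\}$. These terms add up to $[Rd^{\re}\chi(\lambda)]_\mu$.
\end{proof}

We can now prove the main theorem.

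\begin{theorem}\label{main}
Let $A$ be a symmetrizable generalized Cartan matrix. For every $\lambda\in P^+$, the Gram series of the global basis of $V(\lambda)$ is
$$J(\lambda)=S(\lambda)-S(0)\,\chi(\lambda).$$
The Gram series of Lusztig's form on the global basis of $U^-$ is
$$D=-R^{-1}\Big(S(0)+\sum_{\alpha\in\Delta_+^{\re}}\sum_{n\ge1}\{nr_\alpha\}\,e^{-n\alpha}\Big).$$
\end{theorem}

\begin{proof}
Set $X=J(\lambda)-S(\lambda)-(d-d^{\re})\chi(\lambda)$. This series is supported in the weights $<\lambda$, and it is $W$-invariant by Lemmas \ref{Jinv} and \ref{dinv}. By \eqref{red2}, Corollary \ref{vanish} and Lemma \ref{Scoef}, we have $[RX]_\mu=0$ for all $\mu\in P^+$.

Suppose that $X\ne0$, and choose $\mu$ in its support with $|\lambda-\mu|$ minimal. Then $\mu$ is dominant and $[RX]_\mu=[X]_\mu\neq0$, a contradiction. Hence $X=0$ for every $\lambda$.

Now take $\lambda=0$. Since $J(0)=0$ and $\chi(0)=1$, we get $d-d^{\re}=-S(0)$. Both formulas follow.
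\end{proof}

\begin{remark}\
\begin{itemize}
\item[(1)] In finite type there is no dominant weight $<0$, so $S(0)=0$. The substitution $k=a-n$ gives Jantzen's formula in its usual form,
$$J(\lambda)=\sum_{\alpha\in\Delta_+}\ \sum_{0<k<\langle\alpha^\vee,\lambda+\rho\rangle}\{kr_\alpha\}\,\chi(s_\alpha\cdot\lambda+k\alpha).$$
\item[(2)] Under the categorification of $V(\lambda)^\A$ in \cite{KK12}, the contravariant form corresponds to the graded Cartan pairing, up to powers of $q$. So $J(\lambda)$ also lists the graded Cartan determinants of the cyclotomic quiver Hecke algebras.
\end{itemize}
\end{remark}

Let $\mathbf k$ be a field and let $\zeta\in\mathbf k^\times$. The {\it Weyl module} is $V(\lambda)_\zeta=V(\lambda)^\A\otimes_\A\mathbf k$, where $q\mapsto\zeta$. It is a module over the algebra of divided powers, and its simple quotient is the quotient by the radical of the contravariant form.

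The elements $\{m\}$ with $m>0$ are linearly independent in $\Gamma$. On the subgroup they generate, we define three homomorphisms. We let $\ord_\zeta\{m\}$ be the order of vanishing of $q^{2m}-1\in\mathbf k[q]$ at $\zeta$. We put $\log\{m\}=\log m$, and we let $v_p\{m\}$ be the $p$-adic valuation of $m$.

\begin{corollary}\label{sum}
The Weyl module has a filtration $V(\lambda)_\zeta=V^0\supset V^1\supset\cdots$ by submodules such that $V^0/V^1$ is simple and
$$\sum_{j>0}\operatorname{ch}V^j=\ord_\zeta\big(S(\lambda)-S(0)\chi(\lambda)\big).$$
If $\mathbf k=\F_p$ and $\zeta=1$, there is also such a filtration with $v_p$ in place of $\ord_\zeta$.
\end{corollary}

\begin{proof}
Let $O$ be the localization of $\mathbf k[q]$ at $q-\zeta$, with maximal ideal $\mathfrak m$. By Theorem \ref{main}, the Gram determinants are products of cyclotomic polynomials up to units, so they are nonzero in $O$. Let $V^j$ be the image of
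$$\{v\in V(\lambda)^\A\otimes O\mid (v,V(\lambda)^\A)\subset\mathfrak m^j\}.$$
By the theory of elementary divisors, $\sum_{j>0}\dim V^j_\mu$ is the valuation of the Gram determinant at $\mu$.

For the last assertion, take $O=\Z_{(p)}$ with $q=1$. The Gram determinants do not vanish at $q=1$, because the Weyl module is simple there in characteristic zero. So we may replace each $q^m-q^{-m}$ by $(q^m-q^{-m})/(q-q^{-1})$, which specializes to $m$.
\end{proof}

Let $U_\Z$ be the Kostant-Tits form of the enveloping algebra of $\g$, and put $\g_{\Z,\alpha}=\g_\alpha\cap U_\Z$. We normalize the invariant form of $\g$ by $(e_i,f_i)=1/r_i$. Let $\disc(\alpha)\in\Q_{>0}$ be the absolute value of its determinant on $\g_{\Z,\alpha}\times\g_{\Z,-\alpha}$.

\begin{corollary}\label{disc}
The discriminants of the imaginary root spaces are determined by
$$\sum_{\alpha\in\Delta_+^{\im}}\sum_{n\ge1}\log\Big(\frac{\disc(\alpha)}{n^{\mult(\alpha)}}\Big)\,e^{-n\alpha}=-\log S(0).$$
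\end{corollary}

\begin{proof}
At $q=1$, the Gram determinant of $M(\nu)_{\nu-\beta}$ is a nonzero polynomial in $\nu$. By Proposition \ref{KK}, its term of highest degree is
$$\pm\exp\big(\log[D]_{-\beta}\big)\prod_{\alpha,n}(\nu,\alpha)^{\mult(\alpha)\mathcal P(\beta-n\alpha)}.$$

Choose $\Z$-bases $\{x_j\}$ of the lattices $\g_{\Z,-\alpha}$. By \cite[\S2]{Rou}, the negative part of $U_\Z$ has a basis consisting of the ordered products $\prod_jx_j^{n_j}/n_j!$ plus terms of lower PBW degree. As in \cite{KK79}, the term of highest degree of the determinant can be computed on the associated graded algebra, with the form induced by $(\nu,\alpha)$ times the invariant form on each root space. The result is
$$\pm\prod_{\alpha,n}\Big(\disc(\alpha)\,\big((\nu,\alpha)/n\big)^{\mult(\alpha)}\Big)^{\mathcal P(\beta-n\alpha)}.$$
Comparing the two expressions, we get
$$\log d=\sum_{\alpha,n}\log\big(\disc(\alpha)\,n^{-\mult(\alpha)}\big)e^{-n\alpha}.$$
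For real $\alpha$ we have $\disc(\alpha)=1/r_\alpha$, so the real roots contribute exactly $\log d^{\re}$. Finally, $d-d^{\re}=-S(0)$.
\end{proof}

\begin{remark}
Let $I=\{1,2\}$ and $a_{12}=a_{21}=-a$ with $a\ge4$. Write $\chi_{mn}=\chi(-m\alpha_1-n\alpha_2)$. Then
\begin{align*}
-S(0)={}&(\{a\}-2\{1\})\chi_{11}+(\{a-1\}-\{2\})(\chi_{21}+\chi_{12})\\
&+(\{4a-4\}-\{2a-2\})\chi_{22}+\cdots .
\end{align*}
Corollary \ref{disc} gives the discriminants $a$, $a(a-1)/2$ and $a(a-1)^2$ for the roots $\alpha_1+\alpha_2$, $2\alpha_1+\alpha_2$ and $2\alpha_1+2\alpha_2$. These agree with the norms of $[e_1,e_2]$, $\frac12[e_1,[e_1,e_2]]$ and $\frac12[e_2,[e_1,[e_1,e_2]]]$ computed directly.
\end{remark}

\section{Weyl modules and the Gabber-Kac theorem in indefinite type}

From now on, $A$ is indecomposable of indefinite type. We will show that the terms of $S(\lambda)$ with $\alpha$ imaginary and $n=1$ grow too fast to be cancelled.

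Let $z_0>0$ be the radius of convergence of $\sum_{\alpha\in\Delta_+}\mult(\alpha)z^{|\alpha|}$. There is a root $\alpha_*\in\Delta_+^{\im}$ with full support such that $\langle h_i,\alpha_*\rangle<0$ for all $i$ \cite[Theorem 5.6]{Kac}. The Lie algebra $\bigoplus_{j\ge1}\g_{j\alpha_*}$ is free and infinite-dimensional \cite[Proposition 5.5, Corollary 11.12]{Kac}. Hence $z_0<1$.

We call a series $\sum_{\beta\in Q_+} a_\beta e^{-\beta}$ with real coefficients {\it small} if $\sum|a_\beta|z^{|\beta|}$ converges for $0<z<\sqrt{z_0}$. The small series form a ring, and it contains every series with polynomially bounded coefficients.

Fix an integer $N\ge1$. For $\delta\in Q/NQ$, put
$$L_\delta(z)=\sum_{\alpha\in\Delta_+\cap\,\delta}\mult(\alpha)\,z^{|\alpha|}.$$

\begin{lemma}\label{log}
For each $\delta$, there is a number $\omega(\delta)>0$ such that $L_\delta(z)+\omega(\delta)\log(z_0-z)$ extends holomorphically to a neighborhood of $z_0$.

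Consequently, if the functions $\Xi_\delta$ are holomorphic on the unit disc and $\sum_\delta\Xi_\delta L_\delta$ extends holomorphically across $z_0$, then $\sum_\delta\omega(\delta)\,\Xi_\delta=0$ identically.
\end{lemma}

\begin{proof}
For a character $\psi$ of $Q/NQ$, let $R_\psi(z)$ be the image of $R$ under $e^{-\beta}\mapsto\psi(\beta)z^{|\beta|}$. The coefficients of $R$ lie in $\{0,\pm1\}$, so $R_\psi$ is holomorphic on the unit disc. Let $m_\psi$ be its order of vanishing at $z_0$. By the product formula for $R$, the function
$$\log R_\psi(z)+\sum_\delta\psi(\delta)L_\delta(z)=-\sum_{\alpha\in\Delta_+}\sum_{n\ge2}\frac{\mult(\alpha)}{n}\,\psi(n\alpha)\,z^{n|\alpha|}$$
is holomorphic for $|z|<\sqrt{z_0}$.

Fourier inversion now gives the required expansion with some constants $\omega(\delta)$. They are non-negative, since $L_\delta$ has non-negative coefficients. Their sum is $m_1$, which is positive because $\sum_\delta L_\delta$ is singular at $z_0$ by Pringsheim's theorem.

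Every class in $Q/NQ$ contains a root $\beta$ with $\langle h_i,\beta\rangle<0$ for all $i$. To see this, add a large multiple of $N\alpha_*$ to any representative and use \cite[Lemma 5.3]{Kac}. Such a root satisfies $(\alpha,\beta)<0$ for all $\alpha\in\Delta_+$.

By a theorem of Marquis \cite[Theorem A]{Mar}, if $(\alpha,\beta)<0$, then $[x,y]\ne0$ for all non-proportional $x\in\g_\alpha$ and $y\in\g_\beta$. Hence $\mult(\alpha+\beta)\ge\mult(\alpha)$ for all positive roots $\alpha\neq\beta$. This gives $\omega(\delta+\beta)\ge z_0^{|\beta|}\omega(\delta)$, so all $\omega(\delta)$ are positive.

The last assertion holds because $\log(z_0-z)$ is not meromorphic at $z_0$.
\end{proof}

For $\nu\in P^+$ and $w\in W$, put $\beta^\nu_w=\nu-w\cdot\nu$. The elements $\beta_w^\nu\in Q_+$ are distinct, so $e^{-\nu}R\chi(\nu)=\sum_w(-1)^we^{-\beta_w^\nu}$ is small.

\begin{lemma}\label{mainterm}
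Let $v$ be one of the homomorphisms $\ord_\zeta$ and $v_p$. Modulo small series,
$$v\big(e^{-\nu}RS(\nu)\big)\equiv\sum_{w\in W}\sum_{\alpha\in\Delta_+^{\im}}(-1)^w\mult(\alpha)\ v\{c(\nu,\nu-\beta^\nu_w-\alpha)\}\ e^{-\beta^\nu_w-\alpha}.$$
\end{lemma}

\begin{proof}
The right side is the sum of the terms \eqref{term} with $\alpha$ imaginary and $n=1$. In every term, the value of $v$ is polynomially bounded in the height of the exponent. By \eqref{triple}, the number of terms with $\alpha$ real and a given exponent is polynomially bounded. The remaining terms form a small series, because $\sum_\alpha\sum_{n\ge2}\mult(\alpha)e^{-n\alpha}$ is small.
\end{proof}

\begin{theorem}\label{reducible}
Let $A$ be indecomposable of indefinite type. Let $\lambda\in P^+$ and $i\in I$ satisfy $\langle h_i,\lambda\rangle>0$, and let $\zeta$ be a root of unity in a field $\mathbf k$. Assume that $\operatorname{char}\mathbf k>0$ or that $\zeta^{4r_i}\ne1$. Then the Weyl module $V(\lambda)_\zeta$ is reducible.
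\end{theorem}

\begin{proof}
Suppose that $\operatorname{char}\mathbf k=p>0$ and that $\zeta$ has order $m$. Then $\zeta$ is a zero of the cyclotomic polynomial of index $mp^j$ for every $j$. So it suffices to show that, for each complex root of unity $\zeta$ with $\zeta^{4r_i}\neq1$, some Gram determinant vanishes at $\zeta$.

Assume on the contrary that $\ord_\zeta J(\lambda)=0$. Let $N$ be the order of $\zeta^2$. Put $\mathbf 1_\nu(\beta)=1$ if $N$ divides $c(\nu,\nu-\beta)$, and $\mathbf 1_\nu(\beta)=0$ otherwise. This is a function on $Q/NQ$. Multiplying the formula of Theorem \ref{main} by $e^{-\lambda}R^2$, we get
$$R\cdot\ord_\zeta\big(e^{-\lambda}RS(\lambda)\big)=e^{-\lambda}R\chi(\lambda)\cdot\ord_\zeta\big(RS(0)\big).$$
By Lemma \ref{mainterm}, the series
$$\sum_{x,y\in W}\sum_{\alpha\in\Delta_+}(-1)^{xy}\mult(\alpha)\big(\mathbf 1_\lambda(\beta_x^\lambda+\alpha)-\mathbf 1_0(\beta^0_y+\alpha)\big)\,e^{-\beta^\lambda_x-\beta^0_y-\alpha}$$
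is small. Here we have included the real roots, which add only a small series.

Keep the terms $e^{-\beta}$ with $\beta$ in a fixed class $\delta$, and substitute $e^{-\beta}\mapsto z^{|\beta|}$. Lemma \ref{log} yields
\begin{equation}\label{final}
\sum_{x,y}(-1)^{xy}\,\omega(\delta-\beta_x^\lambda-\beta_y^0)\big(\mathbf 1_\lambda(\delta-\beta_y^0)-\mathbf 1_0(\delta-\beta_x^\lambda)\big)\,z^{|\beta_x^\lambda|+|\beta_y^0|}=0.
\end{equation}
The constant term shows that $\mathbf 1_\lambda=\mathbf 1_0$.

The coefficient of $z$ comes from the pairs $(1,s_j)$ for all $j$ and the pairs $(s_j,1)$ with $\langle h_j,\lambda\rangle=0$. When $\langle h_j,\lambda\rangle=0$, the two contributions cancel. Taking $\delta=0$, we obtain
$$\sum_{j:\ \langle h_j,\lambda\rangle>0}\omega(-\alpha_j)\big(1-\mathbf 1_0(-\alpha_j)\big)=0.$$
Hence $\mathbf 1_0(-\alpha_i)=1$. Since $c(0,\alpha_i)=-2r_i$, this means that $\zeta^{4r_i}=1$, a contradiction.
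\end{proof}

Let $\g(A,\F_p)$ be the {\it contragredient Lie algebra} over $\F_p$. It is the $Q$-graded Lie algebra generated by $P^\vee\otimes\F_p$ and the elements $e_i,f_i$, which satisfy the Chevalley relations, and in which every nonzero graded ideal meets $P^\vee\otimes\F_p$ nontrivially. In characteristic zero, the Gabber-Kac theorem says that the corresponding algebra is defined by the Serre relations.

\begin{theorem}\label{GKfails}
Let $A$ be indecomposable of indefinite type, and let $p$ be a prime.
\begin{itemize}
\item[(a)] There is an imaginary root $\alpha$ with $v_p(\disc(\alpha))\neq0$.
\item[(b)] If $p$ divides no $r_i$, then $\dim\g(A,\F_p)_\alpha<\mult(\alpha)$ for some $\alpha$. In particular, $\g(A,\F_p)$ is not defined by the Serre relations.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Assume the contrary. By Corollary \ref{disc},
$$v_pS(0)=\sum_{\alpha\in\Delta_+^{\im}}\sum_{n\ge2}\mult(\alpha)\,v_p(n)\,e^{-n\alpha}.$$
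This series is small, and hence so is $v_p(RS(0))$.

In Lemma \ref{mainterm} with $\nu=0$, all terms with the exponent $-\beta$ carry the same factor $v_p(c(0,-\beta))$. This factor is at least $1$ when $\beta\in pQ$. Therefore the part of $R\sum_\alpha\mult(\alpha)e^{-\alpha}$ supported on $pQ$ is small. Lemma \ref{log} with $N=p$ gives
$$\sum_y(-1)^y\,\omega(-\beta_y^0)\,z^{|\beta^0_y|}=0.$$
But the constant term is $\omega(0)>0$, a contradiction.

(b) Let $\mathfrak l$ be the Lie algebra over $\Z_{(p)}$ generated in $\g$ by $P^\vee$ and the $e_i,f_i$. Then $\mathfrak l_\alpha$ is a lattice of rank $\mult(\alpha)$ in $\g_{\Z,\alpha}\otimes\Z_{(p)}$. Since the $r_i$ are units, invariance of the form and induction on the height give $(\g_{\Z,\pm\alpha},\mathfrak l_{\mp\alpha})\subset\Z_{(p)}$.

If the pairing $\mathfrak l_\alpha\times\mathfrak l_{-\alpha}\to\Z_{(p)}$ is perfect, it follows that $\mathfrak l_{\pm\alpha}=\g_{\Z,\pm\alpha}\otimes\Z_{(p)}$, and so $v_p(\disc(\alpha))=0$. Hence the pairing is degenerate modulo $p$ for the root $\alpha$ found in (a).

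The radicals of these pairings in the positive root spaces of $\mathfrak l\otimes\F_p$ vanish for the simple roots. By invariance, their sum is a graded ideal meeting $P^\vee\otimes\F_p$ trivially. This ideal is killed by the surjection $\mathfrak l\otimes\F_p\to\g(A,\F_p)$, which proves the inequality. The last assertion follows because $\mathfrak l\otimes\F_p$ satisfies the Serre relations.
\end{proof}

\end{document}
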